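\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}

\title{Local constraints induce geometry in regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that local constraints can make a uniformly random regular graph geometric. Consider connected $6$-regular graphs with no $K_4$ and no $K_{2,3}$ whose number of triangles is within $s$ of the maximum. For $\log n\ll s\ll n$ we count them up to a factor $e^{o(s)}$, and prove that almost all of them consist essentially of $s/4$ convex polyhedra wired together at their corners. The rescaled areas of the polyhedra are Gamma distributed, and their shapes follow Thurston's complex hyperbolic volume.

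We also prove a result in every dimension $k\ge2$, with no forbidden subgraphs. A random $2k$-regular graph, conditioned to contain $cn$ copies of a fixed large ball of $\Z^k$, splits exactly into a random regular graph and a union of large closed flat $k$-manifolds. This holds for every $0<c<1$.
\end{abstract}

\section{Introduction}

A $6$-regular graph on $n$ vertices that contains no $K_{2,3}$ has at most $2n$ triangles. If it also contains no $K_4$, then equality forces each component to be a flat torus or Klein bottle. Let $\Hc_s(n)$ be the set of connected $6$-regular graphs on $n$ labeled vertices that have no subgraph $K_4$ or $K_{2,3}$ and at least $2n-s$ triangles. We show that a typical element of $\Hc_s(n)$ is made of large convex polyhedra, and we find their limiting distribution.

The two exclusions only make the triangles fit together along surfaces. These surfaces could have boundary, high genus or very unequal sizes, and all of this occurs in $\Hc_s(n)$. It is entropy that selects closed convex surfaces of one common scale. Every vertex typically sees a perfect triangular lattice out to a distance of order $\sqrt{n/s}$, which can be as large as $n^{1/2-o(1)}$.

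The counting of regular graphs with many triangles goes back to Collet and Eckmann~\cite{CE}. Van der Hoorn, Lippner and Mossel~\cite{HLM} found the logarithmic asymptotics, and proved that the triangles condense into disjoint cliques. Their motivating question was whether local constraints can induce global geometric behavior, and their theorem shows that the triangle count alone does not. We give two positive answers. The first concerns $\Hc_s(n)$. The second keeps their ensemble, with any positive density $c$, and replaces the triangle by a larger subgraph.

\subsection{Probabilistic context}

\subsubsection{Upper tail interpretation}

Let $\Gc_d(n)$ be the set of labeled $d$-regular graphs. Upper tails of subgraph counts in a uniform element of $\Gc_d(n)$ have been studied in~\cite{BD,Gunby,BK} for growing $d$. The optimal structures there are built from cliques and complete bipartite graphs. For fixed $d$, the large deviations of local statistics at speed $n$ only see trees~\cite{BC}. Linearly many short cycles have a cost of order $n\log n$, so geometry has to be sought at this speed.

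The closest rigorous results are those of Benjamini and Ellis~\cite{BE1,BE2}. They classify and count the graphs in which \emph{every} ball of radius $r$ is a lattice ball. When only some vertices are constrained, the classification is no longer available. The lattice can then have boundaries and defects, whose entropy is what we have to control.

\subsubsection{Maximum entropy random graphs and geometry}

The uniform distribution on a set of graphs maximizes entropy under the constraints that define the set. Krioukov~\cite{Kri} argued that strong clustering makes maximum entropy graphs geometric. A similar idea underlies models of emergent space in physics~\cite{CP,Tru,KTB,GV,ACE}, where short cycles are rewarded and prevented from piling up. Our exclusion of $K_4$ and $K_{2,3}$ is an analogue for triangles of the hard-core condition in~\cite{Tru,KTB}. To our knowledge, the evidence that these models are geometric in dimension two or more, once defects are allowed, is numerical or heuristic.

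The polyhedra that appear below were parametrized by Thurston~\cite{Thu} and enumerated in~\cite{ES,EGS}. The local limit of a single uniform one is the subject of~\cite{Loc}. What is new here is that they dominate all the other structures that a graph can form.

\subsection{Results}

Throughout, $n\to\infty$, and ``with high probability'' is abbreviated to w.h.p.

\subsubsection{Number of graphs with many triangles}

\begin{theorem}\label{thm:count}
\begin{enumerate}
\item[(a)] If $0<c<1$ is fixed and $s=\lfloor 2(1-c)n\rfloor$, then
\[
\frac{\log|\Hc_s(n)|}{\log|\Gc_6(n)|}\longrightarrow
\begin{cases}1-19c/30,&c\le 5/6,\\ (7-5c)/6,&c\ge5/6.\end{cases}
\]
\item[(b)] There is an absolute constant $a>0$ such that, for $\log n\ll s\ll n$,
\[
|\Hc_s(n)|=n!\left((a+o(1))\frac{n^2}{s}\right)^{5s/4}.
\]
\end{enumerate}
\end{theorem}

The exponent below $c=5/6$ is that of icosahedra in a locally tree-like graph. At $c=5/6$ the icosahedra use up all the vertices, and beyond this point they must grow.

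\subsubsection{Structure of graphs with many triangles}

By a \emph{fullerene} we mean a simplicial triangulation of the sphere with all degrees $5$ or $6$ (the dual of the usual convention). It has twelve vertices of degree $5$, its \emph{corners}. With equilateral triangles it is isometric to the surface of a convex polyhedron, possibly a doubly covered polygon. Its \emph{shape} is a point of the space $\Mc$ of flat spheres with twelve cone points of angle $5\pi/3$, taken up to similarity. Thurston~\cite{Thu} showed that $\Mc$ is locally modeled on complex hyperbolic $9$-space and has finite volume. Let $\nu$ be the normalized volume.

A \emph{cell} of $G\in\Hc_s(n)$ is a subgraph that is a fullerene. Cells are vertex-disjoint, and an edge can leave a cell only at a corner.

\begin{theorem}\label{thm:structure}
Fix $\ep>0$, let $\log n\ll s\le(1/3-\ep)n$, and let $G$ be uniform in $\Hc_s(n)$. Then w.h.p.\ $G$ has $(1+o(1))s/4$ cells, and they cover all but $o(n)$ vertices.

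If $s=o(n)$, then the empirical distribution over the cells $\sigma$ of
\[
\left(\frac{5s}{2n}|V(\sigma)|,\ \mathrm{shape}(\sigma)\right)
\]
converges in probability to $\mathrm{Gamma}(10,1)\otimes\nu$. Moreover, if $\rho=o(\sqrt{n/s})$, then w.h.p.\ all but $o(n)$ vertices have the same $\rho$-ball as the triangular lattice.
\end{theorem}

When $s$ is of order $n$, typical cells have bounded size, and the proof shows that they follow the Boltzmann law~\eqref{eq:boltz}. Connectedness can be dropped when $s\gg\sqrt n$ (Remark~\ref{rem:conn}).

\subsubsection{Regular graphs with many lattice balls}

Let $k\ge2$ and $d=2k$. Let $B_r$ be the ball of radius $r$ in the graph $\Z^k$. A vertex of a $d$-regular graph is a \emph{centre} if it is the centre of a subgraph isomorphic to $B_r$. A centre determines its copy of $B_r$, so there are at most $n$ copies. Let $\Gc_{d,c,r}(n)$ be the set of graphs in $\Gc_d(n)$ with at least $cn$ copies.

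\begin{theorem}\label{thm:lattice}
For every $k\ge2$ there are $r_0$ and $\eta>0$ such that the following holds for fixed $r\ge r_0$ and $0<c<1$. We have
\[
\frac{\log|\Gc_{d,c,r}(n)|}{\log|\Gc_d(n)|}\longrightarrow 1-c\cdot\frac{k-1}{k}.
\]
\begin{enumerate}
\item[(a)] W.h.p.\ a uniform element of $\Gc_{d,c,r}(n)$ has $cn+O(1)$ centres, and they form a union of connected components. Each of these is the quotient of $\Z^k$ by a group acting freely on $\R^k$. All but $o(n)$ centres lie in components with at least $n^\eta$ vertices.
\item[(b)] W.h.p.\ a uniform \emph{connected} element has $cn+O(1)$ centres, only $O(1)$ edges join them to the other vertices, and the diameter is $\Omega(n^{1/k})$.
\end{enumerate}
\end{theorem}

For small $c$ the copies of $B_r$ could all be disjoint. Part (a) says that they instead assemble into crystals without a single defect. Part (b) gives a flat region of linear size. We do not determine the least $r_0$, nor the exponent for a general subgraph in place of $B_r$.

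\section{Proofs}

The letter $C$ denotes constants that may change from line to line. We use the following standard facts on the configuration model~\cite{Wor}. If all degrees are between $3$ and $12$, a random pairing is connected and has girth at least $5$ with probability bounded away from zero. The same holds for every fixed regular degree $d\ge3$.

\subsection{The number of graphs with a given number of triangles}

Let $G$ be $6$-regular with no $K_4$ or $K_{2,3}$, and let $T(G)$ be its number of triangles. Each neighborhood induces a graph of maximum degree at most $2$ with no $3$- or $4$-cycle. It is therefore a $6$-cycle, a $5$-cycle plus a vertex, or a union of paths. The total number of path components of neighborhoods, isolated vertices included, is
\[
D(G)=6n-3T(G).
\]

Take disjoint copies of the triangles of $G$ and glue them along common edges. This gives a compact surface, whose components we call \emph{pieces}. A half-edge of $G$ lying in no triangle is a \emph{stub}. Interior vertices of a piece have degree $5$ or $6$. Those of degree $5$ are \emph{corners}, and each carries one stub. A boundary vertex $v$ lies in $t_v\le5$ triangles of its piece. Several boundary vertices may come from the same vertex of $G$.

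Suppose a piece has $j$ corners, $\ell$ boundary edges, $h$ boundary cycles and Euler genus $\gamma$. Its Euler characteristic is $\chi=2-\gamma-h$. Put $q=j+\ell$. The Gauss--Bonnet formula gives
\begin{equation}\label{eq:gb}
j+\sum_{v\text{ on the boundary}}(3-t_v)=6\chi,\qquad\text{hence}\qquad j\le6\chi+2\ell .
\end{equation}
So a closed piece is a fullerene, a projective plane with six corners, or a flat torus or Klein bottle. A boundary cycle of length $3$ is itself a triangle of $G$. Hence a piece with boundary is a single triangle or has $\ell\ge4$.

The next two lemmas are proved at the end of this subsection. All sums are over isomorphism classes.

\begin{lemma}\label{lem:sphere}
There is $\kappa>0$ such that for every bounded continuous $g$ on $\Mc$,
\[
\sum_{\substack{\sigma\text{ fullerene}\\T(\sigma)\le X}}\frac{g(\mathrm{shape}(\sigma))}{|\Aut\sigma|}=\kappa X^{10}\int g\,d\nu+o(X^{10}).
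\]
The number of projective planes with at most $X$ triangles is $O(X^5)$.
\end{lemma}

\begin{lemma}\label{lem:border}
For $0<\mu\le1$, the pieces $\Sigma$ with given $j$, $\gamma$ and $\ell\ge1$ satisfy
\[
\sum_\Sigma e^{-\mu T(\Sigma)}\le C^q\,q^\gamma\,\mu^{-5q/6}.
\]
\end{lemma}

The exponent $5/6=10/12$ says that no piece has more moduli per unit of $D$ than a fullerene. Fullerenes then win because they have the largest Euler characteristic.

Define the Boltzmann law on fullerenes by
\begin{equation}\label{eq:boltz}
\mathbb P_\mu(\sigma)=\frac{e^{-\mu T(\sigma)}}{F(\mu)\,|\Aut\sigma|},
\end{equation}
where $F(\mu)$ is the normalizing constant. By Lemma~\ref{lem:sphere}, $F(\mu)\sim10!\,\kappa\mu^{-10}$ as $\mu\to0$. Also $(\mu T,\mathrm{shape})$ converges in law to $\mathrm{Gamma}(10,1)\otimes\nu$, and all moments of $\mu T$ converge.

Suppose $\log n\ll s\le(1/3-\ep)n$ and put $K=\lfloor s/4\rfloor$. The smallest fullerene has $20$ triangles, so there is a $\mu$ with $\E_\mu T=(2n-4K)/K$, and it satisfies $\mu\asymp s/n$. We will prove
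\begin{equation}\label{eq:main}
\log\frac{|\Hc_s(n)|}{n!}=\Psi+o(s),\qquad
\Psi=\mu(2n-4K)+K\log F(\mu)+6K\log\frac{12K}e-K\log\frac Ke .
\end{equation}
If $s=o(n)$ then $\mu\sim5K/n$, and \eqref{eq:main} gives Theorem~\ref{thm:count}(b). If $s\asymp n$ then $\Psi=5K\log n+O(n)$. As $\log|\Gc_6(n)|\sim3n\log n$, this gives part (a) for $c>5/6$. We treat $c<5/6$ alongside \eqref{eq:main}, and $c=5/6$ follows by monotonicity.

\begin{proof}[Proof of Theorem~\ref{thm:count} (Lower bound)]
Take $K$ fullerenes with $2n-4K$ triangles in total. They have $n$ vertices in total. A fullerene has no separating $3$- or $4$-cycle~\cite{Dos}, so it contains no $K_4$ or $K_{2,3}$, and its only triangles are its faces. Match the $12K$ stubs so that contracting the fullerenes gives a connected graph of girth at least $5$. The result lies in $\Hc_s(n)$. Hence
\[
\frac{|\Hc_s(n)|}{n!}\ge\frac{(12K-1)!!}{C\,K!}\,F(\mu)^Ke^{\mu(2n-4K)}\,\mathbb P(T_1+\dots+T_K=2n-4K),
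\]
where the $T_i$ are independent copies of $T$ under $\mathbb P_\mu$.

By the Berry--Esseen theorem, with probability bounded below, $2n-4K-(T_1+\dots+T_{K-1})$ lies between $24$ and $C\sqrt K/\mu$. There is a fullerene with any even number of triangles from $24$ on~\cite{GM}. So $T_K$ takes the required value with probability at least $e^{-C\sqrt K}n^{-C}=e^{-o(s)}$. This proves the lower bound in \eqref{eq:main}.

For $c<5/6$ take $J=\lceil cn/10\rceil$ icosahedra and $n-12J$ vertices with six stubs each, and match the stubs in the same way. This gives at least
\[
e^{-O(n)}\frac{n!\,(6n-60J-1)!!}{J!\,(n-12J)!}=e^{O(n)}n^{3n-19J}
\]
graphs, as required.
\end{proof}

The upper bound comes from a generating function in which the pieces are independent.

\begin{lemma}\label{lem:master}
Let $\Lambda\ge1$, $0<\xi\le1$, $\mu>0$, $x=\xi\Lambda^{-1/3}$ and $\bar\mu=\min(\mu,1)$. Summing over connected labeled $G$ as above with $0<D(G)\le\Lambda$,
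\[
\frac1{n!}\sum_Ge^{-\mu T(G)}x^{D(G)}\le2\exp\Big(e^{-6}\Lambda^2\xi^{12}F(\mu)+\Lambda\sum_{q\ge3}(C\xi\bar\mu^{-5/6})^q\Big).
\]
If each cell $\sigma$ is given an extra weight $w(\sigma)>0$, the same holds with $F(\mu)\E_\mu w$ in place of $F(\mu)$.
\end{lemma}

\begin{proof}
The left side is a sum over isomorphism classes weighted by $1/|\Aut G|$. Call a vertex of $G$ \emph{bare} if it lies in no triangle. We build $G$ from its pieces and bare vertices in two steps. First we partition the boundary vertices into groups, each of which becomes one vertex of $G$. Then we match the stubs. By the orbit--stabilizer theorem we may count all such gluings, and divide by the number of automorphisms of the disjoint union of the pieces and bare vertices. Flat tori and Klein bottles do not occur, since $G$ is connected and $D>0$.

There are $f\le\Lambda$ stubs, and hence at most $(f-1)!!\le2(\Lambda/e)^{f/2}$ matchings. We charge a factor $(\Lambda/e)^{1/2}$ to each stub. A group $v_1,\dots,v_m$ has $u=6-\sum(t_{v_i}+1)$ stubs, each of which also contributes $1$ to $D$. Together they contribute at most
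\[
(\Lambda^{1/2}x)^u\le\Lambda^{u/6}=\Lambda^{-(m-1)}\prod_i\Lambda^{(5-t_{v_i})/6}.
\]
List the boundary vertices in order. Each one starts a new group or joins one of at most $\Lambda$ earlier groups. So the sum of $\prod\Lambda^{-(m-1)}$ over all partitions is at most $2$ to the number of boundary vertices.

The bound now factorizes. A bare vertex has weight at most $\Lambda^3x^6=\Lambda\xi^6$. By \eqref{eq:gb}, a piece has weight
\[
e^{-\mu T}x^q\,2^\ell(\Lambda/e)^{j/2}\Lambda^{\sum(5-t_v)/6}=e^{-\mu T}2^\ell e^{-j/2}\Lambda^\chi\xi^q .
\]
By the exponential formula, the total is at most twice the exponential of the sum of these weights, each divided by the number of automorphisms.

Fullerenes give the first term in the statement, and extra weights enter only there. Projective planes give $O(\Lambda\xi^6\bar\mu^{-5})$ by Lemma~\ref{lem:sphere}. For pieces with boundary we use Lemma~\ref{lem:border} and $q^\gamma\Lambda^\chi\le\Lambda^{2-h}\le\Lambda$. There are $O(q^2)$ triples $(j,\ell,\gamma)$ for each $q$.
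\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count} (Upper bound)]
A graph with $D=0$ is a quotient of the plane by a group with two generators, so there are $n^{O(1)}$ isomorphism classes of them. They are negligible.

Take $\Lambda=3s$, and define $\xi$ by $e^{-6}\Lambda^2\xi^{12}F(\mu)=K$. Then $\xi\asymp\mu^{5/6}s^{-1/12}$, so the second term in Lemma~\ref{lem:master} is $O(s^{3/4})$. For $G\in\Hc_s(n)$ we have $D\le3s$, and $xe^{\mu/3}\le1$. Thus
\[
e^{-\mu T}x^D=e^{-2\mu n}(xe^{\mu/3})^D\ge e^{-\mu(2n-s)}x^{3s}.
\]
It follows that
\[
\log\frac{|\Hc_s(n)|}{n!}\le\mu(2n-s)-3s\log x+K+o(s)=\Psi+o(s),
\]
where we used $x^{12}=e^6K/(\Lambda^6F(\mu))$. This proves \eqref{eq:main}.

For $c<5/6$ take $\Lambda=6n$, $\mu=\frac1{20}\log n$, and $\xi$ a small constant. Then $F(\mu)=O(1/n)$, and the right side of Lemma~\ref{lem:master} is $e^{O(n)}$. Each graph in $\Hc_s(n)$ has weight
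\[
e^{-O(n)}n^{-T/20-D/3}\ge e^{-O(n)}n^{-2n+19cn/10}.
\]
Hence $|\Hc_s(n)|\le e^{O(n)}n^{(3-19c/10)n}$.
\end{proof}

It remains to prove Lemmas~\ref{lem:sphere} and~\ref{lem:border}. Let $S$ be a closed connected surface tiled by unit equilateral triangles. Let $P$ be a nonempty set of \emph{marked} vertices that includes all vertices of degree other than $6$. We say that a Euclidean region \emph{develops} into $S$ if it maps there by a local isometry.

The surface has a Delaunay triangulation $\tau$~\cite{MS,BS}. This is a geodesic triangulation with vertex set $P$, possibly with loops and multiple edges, in which the open circumdisk of each triangle develops into $S\setminus P$. Its dual is the Voronoi decomposition. Every shortest path between complementary subsets of $P$ is an edge of $\tau$. So $\tau$ contains a minimum spanning tree of $P$.

Choose for each triangle of $\tau$ a planar chart that takes the tiling to the standard one. The edges of $\tau$ become lattice vectors. The tangent cone at $p\in P$ consists of $\deg p$ \emph{sectors} of angle $60^\circ$. The \emph{type} of $S$ records:
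\begin{itemize}
\item the combinatorial map $\tau$, labeled canonically from a root;
\item the linear parts of the changes of chart across its edges;
\item the degrees of the marked vertices, and for each half-edge of $\tau$ a closed sector containing it, together with the position of that sector in the adjacent chart.
\end{itemize}
The type and the edge vectors determine $S$. The edge vectors lie in the real vector space $\mathcal V$ of assignments that close up around each triangle and agree across each edge. This space depends only on the type.

\begin{proof}[Proof of Lemma~\ref{lem:sphere}]
On a convex surface, a triangle of shortest paths has angles and area at least those of the plane triangle with the same sides~\cite{Ale}. At a corner, two paths make an angle of at most $150^\circ$. Suppose $p,p'$ are corners of a fullerene $\sigma$ and $pp'$ is the shortest side of a triangle $pp'z$. The largest angle of the plane triangle is then at $p$ or $p'$, and lies between $60^\circ$ and $150^\circ$. Hence
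\begin{equation}\label{eq:three}
|pp'|\cdot|pz|\le8\,\mathrm{area}(\sigma).
\end{equation}
In this proof we mark only the corners, so there are boundedly many types.

\emph{Fullerenes.} By~\cite[Theorems 0.1 and 0.2]{Thu}, see also~\cite[Section 2]{ES}, oriented triangulated spheres of maximum degree at most $6$ are the orbits of positive vectors in a lattice in $\mathbb C^{1,9}$. The squared norm is the number of triangles, and projectivization gives the shape. When the twelve cone points are distinct, the stabilizer is the oriented automorphism group. Counting lattice points in a dilated region of real dimension $20$ gives the claim for compactly supported $g$.

By \eqref{eq:three}, the shapes of unit area whose corners are at mutual distance at least $\theta$ have bounded diameter, and so form a compact set. It thus suffices to show that $O(\theta^2X^{10})$ fullerenes with $T\le X$ have two corners within distance $\theta\sqrt X$.

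Let $v_1,\dots,v_{11}$ be the edge vectors of a minimum spanning tree, in order of increasing length. Its complement is a disk, so these vectors and the type determine the surface. Deleting the last two edges leaves three clusters of corners. Applying \eqref{eq:three} to one corner from each gives $|v_{10}||v_{11}|=O(X)$.

Some leaf edge is different from $v_1$. Its two copies on the boundary of the disk differ by a rotation through $60^\circ$. Since the boundary closes up, this vector is determined by the others. For $|v_{10}|\asymp\delta=O(\sqrt X)$ we therefore have
\[
O\big(\theta^2X\cdot\delta^{16}(X/\delta)^2\big)
\]
choices. The sum over dyadic $\delta$ is $O(\theta^2X^{10})$.

\emph{Projective planes.} Let the largest distance between two corners be $\delta=|pp'|$. Any two noncontractible loops meet. So one of the two corners, say $p$, lies on no such loop shorter than $\delta$. The double cover is a fullerene. Apply \eqref{eq:three} there to nearest lifts of $p$ and $p'$, with $z$ the other lift of $p$. This gives $\delta^2=O(X)$. Taking $z$ farthest from the lift of $p$ then shows that the diameter is $O(X/\delta)$.

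Take a spanning tree of $\tau$ with edges $v_1,\dots,v_5$ of length at most $\delta$. Add an edge $v_6$ that closes a one-sided cycle. Its length is at most twice the diameter. The complement of the six edges is a disk, so the six vectors and the type determine the surface. The boundary of the disk gives
\[
\sum_{i=1}^6(I-R_i)v_i=0,
\]
where the $R_i$ are the linear parts of the side pairings.

Here $R_6$ is a reflection, so $I-R_6$ has rank one. The $R_i$ generate the linear holonomy group, which contains a rotation through $60^\circ$, so no nonzero linear functional is invariant under all of them. Consequently $v_1,\dots,v_5$ satisfy a nontrivial real linear equation, and given them, $v_6$ lies on a line. This leaves $O(\delta^9\cdot X/\delta)$ choices. The sum over dyadic $\delta=O(\sqrt X)$ is $O(X^5)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:border}]
Close $\Sigma$ by attaching a cone of unit triangles, a \emph{cap}, to each boundary cycle. Mark the corners, the boundary vertices and the apexes of the caps. The circumdisk of a unit triangle contains no other lattice point, so the cap triangles belong to $\tau$. We add to the type the set of cap triangles and their edge vectors.

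By \eqref{eq:gb}, $\gamma=O(q)$, so $\tau$ has $O(q)$ edges. The degrees of the marked vertices in the tiling also sum to $O(q)$. The map $\tau$ is a triangulated polygon glued along a one-face map, and the latter is a plane tree with $\gamma$ extra edges. So there are at most $C^q(Cq)^\gamma$ choices for $\tau$. The remaining data have $C^q$ choices. It thus suffices to prove the bound $C^q\mu^{-5q/6}$ for one type.

Order the edges of $\tau$ by length, putting the cap edges first and breaking other ties by label. Call a non-cap edge \emph{forced} if every element of $\mathcal V$ that vanishes on the earlier edges also vanishes on it. Call it \emph{free} otherwise.

\medskip\noindent\emph{Step 1: there are at most $5q/6$ free edges.}
Start with the interior of $\Sigma$ minus its corners, and cut it along the non-cap edges in order. Each cut raises the Euler characteristic by one, and at the end all regions are disks. If the initial region is a disk, every edge is forced. So assume it is not, which implies $\ell\ge4$.

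Let $\Phi$ be the sum of the negatives of the Euler characteristics of the non-disk regions. It starts at $j-\chi$ and ends at $0$. A cut is of one of three kinds.
\begin{itemize}
\item It creates no disk. Then $\Phi$ drops by one, so there are $j-\chi$ such cuts.
\item It separates a disk from its region. Then $\Phi$ is unchanged. The edge is forced, since it occurs once on the boundary of that disk.
\item It turns an annulus or a M\"obius band into a disk. Again $\Phi$ is unchanged. For an annulus whose linear holonomy is a rotation $\zeta\ne1$, the boundary of the disk determines $(1-\zeta)v$, where $v$ is the edge vector. So the edge is forced.
\end{itemize}
Suppose the last kind involves $\alpha$ annuli with trivial linear holonomy and $\beta$ M\"obius bands. These regions are disjoint. Cut the closed surface along their core curves, obtaining $m$ components of Euler genera $\gamma_i$. Then
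\[
\gamma=\sum\gamma_i+\beta+2(\alpha-m+1),\qquad \alpha-m+1\ge0 .
\]
Every component contains a marked vertex. A planar component without a cap has trivial linear holonomy along each boundary curve, so its number of corners is a positive multiple of $6$. Thus $m\le h+\lfloor j/6\rfloor+\sum\gamma_i$, and
\[
\alpha+\beta\le m-1+\gamma-\sum\gamma_i\le\lfloor j/6\rfloor+1-\chi .
\]
By \eqref{eq:gb} we have $\lfloor j/6\rfloor\le\chi+\lfloor\ell/3\rfloor$ and $-\chi\le(2\ell-j)/6$. The number of free edges is therefore at most
\[
j-\chi+1+\lfloor\ell/3\rfloor\le\frac{5j}6+\frac\ell3+1+\lfloor\ell/3\rfloor\le\frac{5(j+\ell)}6 ,
\]
where the last inequality uses $\ell\ge4$.

\medskip\noindent\emph{Step 2: free edges are well separated.}
The argument is the usual one for relative neighborhood graphs~\cite{Tou}. The longest side of a non-acute triangle of $\tau$ is forced. Hence both angles opposite a free edge are acute. Its midpoint then lies on the dual Voronoi edge, and its closed diametral disk contains no marked point other than its ends.

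Suppose distinct free edges $pz$ and $pz'$ make an angle less than $60^\circ$ at $p$, with $pz$ earlier. Develop the fan of triangles of $\tau$ between them. After inversion in $p$, the Delaunay condition says that the rim of the fan is convex. So its vertices lie in the closed circumdisk of $pzz'$. The intermediate vertices avoid the two diametral disks, which cover the triangle $pzz'$.

The rim thus lies in the minor circular segment cut off by $zz'$, whose diameter is $|zz'|<|pz'|$. All rim edges precede $pz'$, so $pz'$ is forced, a contradiction. It follows that at most two free edges start in any closed sector.

\medskip\noindent\emph{Step 3: encoding.}
Let $V_p$ be the closed Voronoi cell of $p$, regarded as a subset of the tangent cone. It is cut out by the inequalities $\langle y,v\rangle\le|v|^2/2$, where $v$ runs over the edges of $\tau$ at $p$ that make an acute angle with $y$. For each sector at $p$, list the lattice vectors $u$ in it with $u/2\in V_p$. Order them by length, breaking ties by a fixed rule. An edge $v$ can exclude $u$ only if $|v|<|u|$. So \emph{the part of a list up to length $L$ depends only on the edges shorter than $L$}.

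Each entry gives a vertex or edge midpoint of the tiling, together with a shortest path from it to $P$. Only Voronoi vertices have more than two such paths, and they have $O(q)$ paths in total. Hence the lists have total length $O(T(\Sigma))$.

By Step 2, each free edge occurs in the list of the sector of its first half-edge. Encode $\Sigma$ by the set of free edges and their positions in these lists. The positions sum to $O(T(\Sigma))$, again by Step 2.

We claim that the code determines $\Sigma$ within its type. Suppose two surfaces have the same code but different edge vectors. Let $L$ be the least length, in either surface, of an edge on which they differ. In a surface attaining $L$, take the first such edge $e$. The difference of the two assignments lies in $\mathcal V$, so $e$ is free. All edges shorter than $L$ agree, so the lists agree up to length $L$. The position of $e$ then gives the same vector in both surfaces, a contradiction.

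Summing over codes and using Step 1, the type contributes at most
\[
C^q\Big(1+\sum_{i\ge1}e^{-\mu i/C}\Big)^{5q/6}\le C^q\mu^{-5q/6}.\qedhere
\]
\end{proof}

\subsection{The structure of graphs with a given number of triangles}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $g$ be a function on fullerenes with $|g|\le1$, possibly depending on $n$. Let $Y$ be the sum of $g$ over the cells of $G$. Repeat the proof of the upper bound with the extra weight $w=e^{\theta g}$, where $|\theta|\le1$. The term $K$ becomes $K\E_\mu e^{\theta g}$, and nothing else changes. Dividing by \eqref{eq:main}, we obtain
\[
\E\,e^{\theta(Y-K\E_\mu g)}\le\exp\big(K\E_\mu(e^{\theta g}-1-\theta g)+o(s)\big)\le e^{K\theta^2+o(s)}.
\]
Markov's inequality with small $\theta$ of either sign shows that w.h.p.
\begin{equation}\label{eq:lln}
Y=K\E_\mu g+o(s).
\end{equation}

The choice $g=1$ gives the number of cells. Now take $g=\min(\mu T/M,1)$ with $M$ large. Since $\mu T$ is uniformly integrable, the cells contain at least $(1-o(1))(2n-4K)$ triangles. A cell has $T/2+2$ vertices, so the cells cover $n-o(n)$ vertices.

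If $s=o(n)$, then $\mu\sim5s/(4n)$. The limit of the empirical distribution follows from \eqref{eq:lln} and the convergence of $(\mu T,\mathrm{shape})$.

For the last assertion fix $\theta>0$. By the same uniform integrability, w.h.p.\ all but $\theta n$ vertices lie in cells whose rescaled size and shape belong to a fixed compact subset of $(0,\infty)\times\Mc$. In such a cell, all but a fraction $\theta$ of the vertices are centres of embedded flat disks of radius $\Omega_\theta(\sqrt{n/s})$. These disks avoid the corners, so they meet no other edges of $G$. Let $\theta\to0$.
\end{proof}

\begin{remark}\label{rem:conn}
Connectedness was used in the upper bound only to exclude flat tori and Klein bottles. Those with at most $X$ triangles have $\sum1/|\Aut|=O(X)$. Indeed, there are $O(m)$ sublattices of index $m$ on average, and each torus has at least $m$ automorphisms. There are $O(1)$ Klein bottles with given glide length $u$ and width, each with $\Omega(u)$ automorphisms. These pieces thus add $O(n/s)$ to the exponent in Lemma~\ref{lem:master}. For $s\gg\sqrt n$ this is $o(s)$, and both theorems hold without connectedness.
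\end{remark}

\subsection{Lattice balls}

In this subsection $C$ depends only on $k$, and $r$ is large in terms of $k$. The vertices of $B_{r-1}$ have degree $d$ in $B_r$, so the $(r-1)$-ball of a centre is a lattice ball. A component of a graph is \emph{perfect} if all its vertices are centres. It is \emph{mixed} if some but not all are.

We use the theorem of Benjamini and Ellis~\cite{BE1} that a connected graph whose $3$-balls are all lattice balls is covered by $\Z^k$, as a quotient by a group of automorphisms. For a perfect component, every nontrivial element of this group moves every vertex by more than $2r$. The group therefore acts freely on $\R^k$.

Write $\partial U$ for the set of vertices outside $U$ that have a neighbor in $U$. The main point is that a flat region has entropy proportional to its boundary, whatever its volume. We prove this last.

\begin{lemma}\label{lem:flat}
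Let $G$ be $d$-regular with at most $n$ vertices. Let $U$ be a set of vertices, all within distance $r/2$ of a centre, that contains no entire component. If $|\partial U|=b\ge1$, there are at most $n^{Cb}$ possible isomorphism classes of $G[U]$.
\end{lemma}

Deleting one vertex shows that there are at most $n^C$ perfect connected graphs with at most $n$ vertices.

\begin{lemma}\label{lem:layer}
Fix $\theta>0$ and let $r$ be large in terms of $k$ and $\theta$. Every mixed component has a proper subset $U$, within distance $r/2$ of its centres, that consists of all its centres and $m\ge r/5$ other vertices, and satisfies $|\partial U|\le2\theta m$.
\end{lemma}

\begin{proof}
Let $A_i$ be the set of vertices of the component within distance $i$ of a centre, and put $f(i)=|A_i\setminus A_0|$. We first show that $f(\lceil r/4\rceil)\ge r/4$. This is clear if all these layers are nonempty.

Otherwise all balls of radius $r/2$ in the component are lattice balls, and it is a quotient of $\Z^k$. A vertex is then a non-centre exactly when some nontrivial group element moves a lift of it by at most $2r$. If an element $\phi$ does so to $y$, it does so to every point of a geodesic from $y$ to $\phi y$. The first $\lceil r/4\rceil$ of these points project to distinct non-centres, as required.

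Next, $f(i)\le(2r+1)^kf(1)$ for $i\le r/2+1$, since the vertices counted lie in lattice balls around $A_1\setminus A_0$. So $f(i+1)\le(1+\theta)f(i)$ for some $r/4\le i\le r/2$. Take $U=A_i$, deleting one non-centre if $A_i$ is the whole component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Put $t=\lceil cn\rceil$. Let $m!\,p(m)$ be the number of labeled graphs on $m$ vertices with all components perfect, and let
\[
g(m)=\frac{(dm-1)!!}{(d!)^m\,m!}.
\]
Combining such a graph on $t$ vertices with a regular graph of girth at least $5$ gives
\[
|\Gc_{d,c,r}(n)|=\Omega(Z),\qquad Z=n!\,p(t)\,g(n-t).
\]

We need to compare nearby values of $g$ and $p$. Since $g(m+1)\ge(m+1)^{k-1}g(m)/d!$, we have
\begin{equation}\label{eq:g}
g(n-t-e)\le g(n-t)\,(C_c/n)^e\qquad(0\le e\le n-t),
\end{equation}
where $C_c$ depends on $k$ and $c$. For $p$ we use
\[
m\,p(m)=\sum_H\frac{|V(H)|}{|\Aut H|}\,p(m-|V(H)|),
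\]
where $H$ runs over perfect connected graphs. There are at most $n^C$ terms, and each $H$ has at least $|B_r|$ vertices.

For every $N\ge N_0=(2r+1)^k$, the circulant graph on $\Z/N$ with generators $1,2r+1,\dots,(2r+1)^{k-1}$ is perfect and has at most $CN$ automorphisms. Hence $p(m)\ge p(m-N)/(Cn)$ for $N_0\le N\le m\le n$. Also $N_0\le C|B_r|$. Starting from $t'\le t+e$ vertices, remove components until at most $t-N_0$ vertices remain, and then add one circulant. This gives
\begin{equation}\label{eq:p}
p(t')\le n^{C(1+e/r)}p(t)\qquad(t'\le t+e,\ e\ge0).
\end{equation}

Now let $G\in\Gc_{d,c,r}(n)$ have $t'$ vertices in perfect components. Let $U$ be the union of the sets given by Lemma~\ref{lem:layer} in its mixed components. Put $b=|\partial U|$ and $e=t'+|U|-t$. There are at least $t$ centres, so $e$ is at least the number of non-centres in $U$. Hence $b\le2\theta e$, and $e\ge r/5$ if there is a mixed component.

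By Lemma~\ref{lem:flat} there are $n^{Cb}$ choices for $G[U]$ and the edges leaving it. The graph on the other $n'=n-t-e$ vertices has prescribed degrees, all but $b$ of them equal to $d$. There are at most $(d!)^b\,n'!\,g(n')$ such graphs. So the number of $G$ with given $t'$, $|U|$ and $b$ is at most
\begin{equation}\label{eq:mixed}
n!\,p(t')\,n^{Cb}\,g(n-t-e)\le Z\,n^{C+Ce/r+2C\theta e}(C_c/n)^e\le Z\,n^{C-e/2}.
\end{equation}
For the last inequality we take $\theta$ small and then $r$ large, both in terms of $k$.

Summing over the at most $(n+1)^3$ parameter values shows that $|\Gc_{d,c,r}(n)|=n^{O(1)}Z$, and that w.h.p.\ $e\le C$. For $r>5C$ there is then no mixed component, and there are $t+O(1)$ centres. We have $1/(Cn)\le p(t)\le e^t\exp(\sum_mm^Ce^{-m})$. Thus
\[
\log Z=(1+(k-1)(1-c))\,n\log n+O(n).
\]
Since $\log|\Gc_d(n)|\sim kn\log n$, this gives the stated limit.

Suppose that $\ep n$ vertices lie in perfect components of size at most $n^\eta$. Then there are at least $J=\lceil\ep n^{1-\eta}\rceil$ such components. By \eqref{eq:p}, these configurations contribute at most $n^Cp(t)\,n^{C\eta J}/J!$ to $p(t')$. For small $\eta$ this is at most $e^{-J}p(t)$, which completes (a).

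For (b), take a perfect circulant on $t+2|B_r|$ vertices and a connected regular graph on the other vertices. Join them by switching one edge of each. This destroys at most $2|B_r|$ centres, and gives at least $n!\,g(n-t)\,n^{-O(1)}$ connected graphs in $\Gc_{d,c,r}(n)$. Perfect connected graphs are negligible in comparison.

All other connected graphs have $t'=0$. For them the left side of \eqref{eq:mixed} is at most $n!\,g(n-t)\,n^{-e/2}$. So w.h.p.\ $e=O(1)$ and $b=O(1)$. The set $U$ contains all non-centres adjacent to centres, with at most one exception, which proves the first two claims of (b).

Finally consider the flat manifold $M$ associated with $U$ in the proof below. The points within distance $\rho\ge1$ of its frontier have volume $O(b\rho^k)$, since they are reached by straight segments from $O(b)$ faces. As $|U|\ge cn$, some vertex is at distance $\Omega(n^{1/k})$ from $\partial U$.
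\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Fill every hypercube subgraph of $G$ with a unit cube. Let $M$ be the union of the open cubes, of all dimensions, that have a vertex in $U$. The open star of each vertex of $U$ is a copy of $(-1,1)^k$. So $M$ is a flat manifold whose changes of chart are automorphisms of $\Z^k$, and its cubical structure determines $G[U]$.

The metric completion of $M$ adds a \emph{frontier} made of $O(b)$ faces, and every component of $M$ has nonempty frontier. Let $\delta(x)$ be the distance from $x$ to the frontier, and put $M_\rho=\{\delta<\rho\}$. The open Euclidean ball of radius $\delta(x)$ develops into $M$ around $x$. Call a segment with both ends on the frontier a \emph{bridge} if both of its halves are shortest paths from its midpoint to the frontier. The open ball with a bridge as diameter develops into $M$.

\medskip\noindent\emph{The code.}
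Put $R=10^4\sqrt k$. Record the $O(b)$ cubes meeting $M_R$, with their gluings, frontier faces and a choice of coordinates. Partition the unit sphere of $\R^k$ into boundedly many sets of diameter at most $1/100$.

For an oriented bridge of length at least $2R$, let $y$ and $y'$ be vertices nearest to its points at distance $R/2$ from its start and from its end. Its \emph{class} consists of $y$ and the set containing its direction, in coordinates at $y$. For each class that occurs, choose one bridge. Record $y'$, the lattice vector from $y$ to $y'$ along the bridge, and the resulting change of coordinates. There are $O(b)$ classes and each vector has length $O(n)$. So there are at most $n^{Cb}$ codes.

\medskip\noindent\emph{Reduction to bridges.}
Let $M$ and $M'$ have the same code. We show that the identification of $M_R$ with $M'_R$ extends to an isometry $\iota:M_\rho\to M'_\rho$ for every $\rho$. Extensions are unique, because every component of $M_\rho$ meets $M_R$. So we may pass to increasing limits, and it suffices to extend $\iota$ slightly beyond a given $\rho\ge R$.

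Let $\delta(x)=\rho$. Near the start of each shortest path from $x$ to the frontier, $\iota$ continues to a local isometry on a neighborhood of $x$. We claim that these continuations coincide.

This is enough. A point of $M_\rho$ close to $x$ can be joined to one of these paths within $M_\rho$, near $x$, by following its own shortest path for a short time. So the common continuation agrees with $\iota$ near $x$. The same applies to $\iota^{-1}$, and by compactness both maps extend to level $\rho+\ep$.

If two shortest paths from $x$ are not opposite, the open $\rho$-balls around their far ends overlap arbitrarily close to $x$, inside $M_\rho$. The two continuations then agree. It remains to treat the two halves of a bridge $\beta$ with midpoint $x$.

\medskip\noindent\emph{Crossing a bridge.}
Let $\beta_0$ be the recorded bridge in the class of $\beta$, and let its length be $2\rho_0$. Parametrize both by arc length, in coordinates at $y$. Then
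\[
|\beta(u)-\beta_0(u)|\le u/100\qquad(u\ge R/2).
\]
Let $O$ and $O_0$ be their open diametral balls. Both contain a neighborhood of $y$, so their developments agree on $O\cap O_0$. In particular, neither ball contains the far end of the other bridge. It follows that $|\rho-\rho_0|\le\min(\rho,\rho_0)/100$.

Let $Q$ be the open ball with diameter $yy'$. Its closure lies in $O_0$, its radius is at least $0.48\rho$, and its centre is within $\rho/30$ of $x$. Since $M'$ has the same record, we have developments $\phi:\overline Q\to M$ and $\phi':\overline Q\to M'$ with $\iota\phi=\phi'$ near $y$ and near $y'$. This equality propagates along connected subsets of $\phi^{-1}(M_\rho)$.

Writing $B(z,u)$ for the open Euclidean ball, the three convex sets
\[
Q\cap O\cap B(\beta(0),\rho),\qquad Q\cap O\cap B(\beta(2\rho),\rho),\qquad Q\cap B(\beta_0(2\rho_0),0.9\rho_0)
\]
lie in $\phi^{-1}(M_\rho)$. The first contains points near $y$, and the points of $\beta$ just before $x$. The second contains the points of $\beta$ just after $x$. The third contains points near $y'$. The second and third both contain $\beta_0(5\rho_0/4)$.

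Hence $\iota\phi=\phi'$ on both sides of $x$, and both continuations equal $\phi'\phi^{-1}$. This proves the claim. So $M$ and $M'$ are isomorphic as cubical manifolds.
\end{proof}

\end{document}
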